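\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=.9in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\ee}{\varepsilon}
\newcommand{\uu}{\mathcal{U}}
\newcommand{\tv}{\mathrm{TV}}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Upper estimates, Johnson graphs, and fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the weakly null sequences of a Banach space satisfy a nontrivial upper estimate exactly when Lipschitz maps from the Johnson graphs into weakly compact subsets of the space concentrate. It follows that the uniform Banach--Saks property has a metric characterization and is stable under coarse Lipschitz embeddings, and that every space with a nontrivial upper estimate has the weak fixed point property. We also show that the exponent of the estimate is not stable under coarse Lipschitz embeddings.
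\end{abstract}

\thanks{2020 \textit{Mathematics Subject Classification}. Primary: 46B80; Secondary: 46B03, 46B85, 47H10.}
\thanks{\textit{Key words}: Upper estimates, Banach--Saks property, Johnson graphs, weak fixed point property}

\maketitle

\section{Introduction}

All Banach spaces in this paper are real. A sequence $(y_n)$ is \emph{$C$-dominated} by $(v_n)$ if $\|\sum a_ny_n\|\leqslant C\|\sum a_nv_n\|$ for all $(a_n)\in c_{00}$. A space has \emph{property $(S_p)$} if each of its weakly null sequences has a subsequence dominated by the $\ell_p$ basis. Knaust and Odell \cite{KO}, \cite{KO2} discovered that upper $c_0$ and $\ell_p$ estimates of this kind are automatically uniform. Freeman \cite{F} removed the restriction on the dominating basis, and Causey \cite{C} extended the result to the repeated averages hierarchy.

\begin{theorem}[\cite{F}]\label{freeman}
Let $(v_n)$ be a seminormalized basic sequence. If each weakly null sequence in a Banach space $Y$ has a subsequence dominated by $(v_n)$, then for some $C$, each weakly null sequence in $B_Y$ has a subsequence $C$-dominated by $(v_n)$.
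\end{theorem}

We say that $Y$ has a \emph{nontrivial upper estimate} if the hypothesis of Theorem \ref{freeman} holds for some $(v_n)$ which is not equivalent to the $\ell_1$ basis. We say that $Y$ has the \emph{uniform Banach--Saks property} if, in addition, it is reflexive. In such a space every sequence in the unit ball has a subsequence whose Ces\`aro means converge at a rate depending only on the space (see Lemma \ref{linear}).

In nonlinear geometry, upper estimates have entered through a stronger hypothesis, asymptotic uniform smoothness, which controls weakly null trees as well as sequences. For infinite $M\subset\nn$, let $[M]$ and $[M]^k$ be the sets of infinite and of $k$-element subsets of $M$. The Hamming distance between $\{a_1<\ldots<a_k\}$ and $\{b_1<\ldots<b_k\}$ is $|\{i:a_i\neq b_i\}|$. The basic result is due to Kalton and Randrianarivony.

\begin{theorem}[\cite{KR}]\label{kr}
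Let $Y$ be reflexive and asymptotically uniformly smooth of power type $p>1$. There is a constant $C$ such that every $f:[\nn]^k\to Y$ which is Lipschitz for the Hamming distance satisfies $\diam f([M]^k)\leqslant Ck^{1/p}\Lip(f)$ for some $M\in[\nn]$.
\end{theorem}

A map $F:X\to Y$ is a \emph{coarse Lipschitz embedding} if there is $C$ such that
$$C^{-1}\|x-x'\|-C\leqslant \|F(x)-F(x')\|\leqslant C\|x-x'\|+C\qquad (x,x'\in X).$$
Uniform homeomorphisms between Banach spaces are examples. From Theorem \ref{kr}, Baudier, Kalton, and Lancien \cite{BKL} deduced that a space which coarse Lipschitz embeds into a reflexive, asymptotically uniformly smooth space is reflexive, and Braga \cite{Br} deduced that it has the Banach--Saks property. The Banach--Saks property of the target does not suffice for either conclusion. By the construction of Ribe \cite{Ri}, if $p_n\downarrow1$, the Banach--Saks space $(\oplus_n\ell_{p_n})_{\ell_2}$ is uniformly homeomorphic to its direct sum with $\ell_1$.

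Our purpose is to determine the nonlinear content of upper estimates for sequences. Hamming graphs cannot be used for this, as we explain in Section \ref{idea}. We use instead the \emph{Johnson graphs} $J_k$, whose embeddings into Banach spaces were studied in \cite{BLS}. The graph $J_k$ is the set $[\nn]^k$ with the metric $d(A,B)=|A\setminus B|$. Our main result is the following.

\begin{theorem}\label{main1}
For a Banach space $Y$, the following are equivalent.
\begin{enumerate}
\item $Y$ has a nontrivial upper estimate.
\item $Y$ has property $(S_p)$ for some $p>1$.
\item For every $\ee>0$ there is $k_0$ such that for every $k\geqslant k_0$ and every Lipschitz map $f:J_k\to Y$ with relatively weakly compact range, there exists $M\in[\nn]$ with
$$\diam f([M]^k)\leqslant \ee k\Lip(f).$$
\end{enumerate}
\end{theorem}

The equivalence of $(1)$ and $(2)$ follows from Theorem \ref{freeman} by known arguments. The new part is that they imply $(3)$. If we omit the restriction on the range in $(3)$, we obtain a purely metric condition. Let $\Delta_\infty$ be the infinite Hamming cube, that is, the set of finite subsets of $\nn$ with the metric $|A\triangle B|$.

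\begin{theorem}\label{main2}
For a Banach space $Y$, the following are equivalent.
\begin{enumerate}
\item $Y$ has the uniform Banach--Saks property.
\item Condition $(3)$ of Theorem \ref{main1} holds for all Lipschitz maps $f:J_k\to Y$.
\item $Y$ is reflexive, and the graphs $J_k$ do not embed into $Y$ with uniformly bounded distortion.
\item $Y$ is reflexive, and $\Delta_\infty$ has no bi-Lipschitz embedding into $Y$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{stable}
If $X$ coarse Lipschitz embeds into a space with the uniform Banach--Saks property, then $X$ has the uniform Banach--Saks property. In particular, $X$ is reflexive.
\end{corollary}

Theorem \ref{main2} is an asymptotic counterpart of the characterization of nontrivial type by finite Hamming cubes, due to Bourgain, Milman, and Wolfson \cite{BMW}. Braga \cite[Problem 3.7]{Br} asked whether condition $(4)$ characterizes the Banach--Saks property. Fovelle \cite{Fo} observed that Ribe's space gives a negative answer. Theorem \ref{main2} identifies the property which $(4)$ does characterize.

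Our second application is to fixed points. A space has the \emph{weak fixed point property} if every nonexpansive self-map of a nonempty, weakly compact, convex subset has a fixed point. Alspach \cite{Al} showed that $L_1$ fails this property. It was recently established for reflexive spaces \cite{OAI}, and then for spaces with the Radon--Nikod\'ym property (see \cite[Section 6]{Ba}). Barroso \cite{Ba} established it for spaces isomorphic to subspaces of $c_0$, and his Proposition 5.3 covers spaces with $(S_p)$ for $p>(3+\sqrt5)/2$. We show that any nontrivial estimate is enough.

\begin{theorem}\label{fpp}
Every Banach space with a nontrivial upper estimate has the weak fixed point property.
\end{theorem}

The hypothesis is isomorphic. Thus the theorem applies to every equivalent norm on $c_0(\ell_p)$ for $1<p<\infty$, on the compact operators on $\ell_2$, and on the James tree space. Spaces of nontrivial type and asymptotically uniformly smooth spaces also satisfy the hypothesis.

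Finally, we show that the exponent cannot be retained in Corollary \ref{stable}.

\begin{theorem}\label{example}
For all $1<q<p<\infty$, the space $\ell_q$ coarse Lipschitz embeds into a reflexive space with property $(S_p)$.
\end{theorem}

\begin{rem}
Composing this embedding with $A\mapsto 1_A\in\ell_q$ gives maps on the graphs $J_k$ with bounded Lipschitz constants whose diameter on every $[M]^k$ is of order $k^{1/q}$. So, in contrast to Theorem \ref{kr}, the factor $\ee k$ in Theorem \ref{main1} cannot be replaced by $Ck^\alpha$ with $\alpha<1$ depending only on $p$.
\end{rem}

\begin{rem}
Our hypothesis is the level $\xi=0$ of the hierarchy of upper estimates in \cite{C}. At the levels $\xi\geqslant1$, those estimates hold in every space with the weak Banach--Saks property \cite[Section 7]{C}, and hence in Ribe's space and in $L_1$. Therefore neither Corollary \ref{stable} nor Theorem \ref{fpp} extends to a higher level.
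\end{rem}

\section{The Kalton--Randrianarivony argument}\label{idea}

We recall why Theorem \ref{kr} holds, in order to isolate the difficulty which arises for sequences. Let $f:[\nn]^k\to Y$ be $1$-Lipschitz, with $Y$ reflexive. Sending the elements of a set to infinity, beginning with the largest, and taking weak limits, we extend $f$ to a map $g$ on sets with at most $k$ elements. If $A_i$ consists of the first $i$ elements of $A$, then
$$f(A)-g(\varnothing)=\sum_{i=1}^k\bigl(g(A_i)-g(A_{i-1})\bigr).$$
The summands form a branch of a weakly null tree in $B_Y$, and asymptotic smoothness bounds the sum. An upper estimate for sequences does not apply. The $i$th summand depends on $A_{i-1}$, so different summands come from different sequences.

For the Hamming distance this obstruction cannot be removed. The space $Y=(\oplus_k\ell_1^k(\ell_2))_{\ell_2}$ has the uniform Banach--Saks property (Remark \ref{hamming}), but
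$$\{a_1<\ldots<a_k\}\mapsto(e_{a_1},\ldots,e_{a_k})\in\ell_1^k(\ell_2)$$
multiplies all Hamming distances by $\sqrt2$. In particular, $Y$ has no equivalent asymptotically uniformly smooth norm. By Theorem \ref{main2}, it contains the Hamming graphs with bounded distortion but not the Johnson graphs. The analogous separation for coarse embeddings is asked for in \cite[Problem 4.4]{BLMS}, and we do not address it.

The Johnson metric allows us to delete an element at unit cost, even though this changes the position of all later elements. We use this twice. Suppose that a functional grows at a fixed positive rate along the vectors $g(A_i)$. Cut an initial segment of $A$ into blocks $B_1<\ldots<B_r$ of rapidly increasing sizes. Deleting $B_1,\ldots,B_{j-1}$ costs little compared with $|B_j|$, so the functional is large on each of the vectors $(g(B_j)-g(\varnothing))/|B_j|$. These vectors do not depend on the earlier blocks. They still come from $r$ different sequences, one for each block size.

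However, each of them is an average of differences $g(D)-g(D\setminus\{\min D\})$, and these lie in $B_Y$ whatever the size of $D$. We select one good difference from each block, and lengthen the sets $D$ to a common size while hardly decreasing the value of the functional. By Ramsey's theorem, the resulting $r$ vectors behave like terms of a single weakly null sequence. This contradicts the upper estimate.

\section{Domination by a basis and Ces\`aro means}

Fix a free ultrafilter $\uu$ on $\nn$. For a bounded function $h:[\nn]^k\to\rr$, put
$$\Lim h=\lim_{n_1,\uu}\ldots\lim_{n_k,\uu}h(\{n_1,\ldots,n_k\}).$$
For finite sets, $E<F$ means that each element of $E$ is less than each element of $F$. The next proposition records two standard facts from the theory of spreading models.

\begin{proposition}\label{lim}
\begin{enumerate}[(i)]
\item Given countably many bounded functions $h_j:[\nn]^{k_j}\to\rr$, there is $M\in[\nn]$ such that for each $j$, $h_j(F)\to\Lim h_j$ as $\min F\to\infty$ with $F\in[M]^{k_j}$.
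\item If $(y^1_n),\ldots,(y^k_n)$ are weakly null sequences and $I\subset\{1,\ldots,k\}$, then
$$\Lim\Bigl\|\sum_{i\in I}y^i_{n_i}\Bigr\|\leqslant\Lim\Bigl\|\sum_{i=1}^ky^i_{n_i}\Bigr\|.$$
\end{enumerate}
\end{proposition}

\begin{proof}
$(i)$ Extend $h_j$ to smaller sets by $h_j(E)=\lim_{n,\uu}h_j(E\cup\{n\})$. Choose the elements $m_1<m_2<\ldots$ of $M$ so that $|h_j(E\cup\{m_i\})-h_j(E)|<2^{-i}$ whenever $j\leqslant i$, $E\subset\{m_1,\ldots,m_{i-1}\}$, and $|E|<k_j$.

$(ii)$ For fixed $n_1,\ldots,n_{i-1}$, the function
$$y\mapsto\lim_{n_{i+1},\uu}\ldots\lim_{n_k,\uu}\Bigl\|y+\sum_{j\neq i}y^j_{n_j}\Bigr\|$$
is convex and continuous, hence weakly lower semicontinuous. So replacing the $i$th sequence by zero does not increase the iterated limit.
\end{proof}

For $r\in\nn$, define
$$b_r(Y)=\sup\Bigl\{\inf_{F\in[\nn]^r}\Bigl\|\sum_{n\in F}y_n\Bigr\|:(y_n)\subset B_Y\text{ is weakly null}\Bigr\}\leqslant r.$$
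Applying this definition to the tails of the subsequence given by Proposition \ref{lim}$(i)$, we see that $\Lim\|\sum_{i=1}^ry_{n_i}\|\leqslant b_r(Y)$ for each weakly null $(y_n)\subset B_Y$. The first part of the next lemma goes back to Rakov \cite{Ra}.

\begin{lemma}\label{linear}
\begin{enumerate}[(i)]
\item Let $N\geqslant2$ be an integer, let $0<\alpha<1$, and suppose that $b_{N^j}(Y)<CN^{j\alpha}$ for all $j\in\nn$. Then for $1<p<1/\alpha$, the space $Y$ has $(S_p)$ with a uniform constant. In particular, $b_r(Y)=O(r^{1/p})$.
\item The following are equivalent: $Y$ has a nontrivial upper estimate; $b_r(Y)<r$ for some $r$; $b_r(Y)/r\to0$; $Y$ has $(S_p)$ for some $p>1$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ Let $(y_n)\subset B_Y$ be weakly null. By Proposition \ref{lim}$(i)$, we may pass to a subsequence such that every sum of $N^j$ distinct terms with indices at least $j$ has norm less than $CN^{j\alpha}$. Let $y^*\in B_{Y^*}$ and $\lambda_j=CN^{j(\alpha-1)}$. For either sign, fewer than $N^j$ indices $n\geqslant j$ satisfy $\pm y^*(y_n)\geqslant\lambda_j$. So at most $3N^j$ indices satisfy $|y^*(y_n)|\geqslant\lambda_j$. With $1/p+1/p'=1$,
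$$\sum_n|y^*(y_n)|^{p'}\leqslant3N+\sum_{j=1}^\infty3N^{j+1}\lambda_j^{p'}.$$
The right side is finite because $p'(1-\alpha)>1$, and it depends on neither $(y_n)$ nor $y^*$. H\"older's inequality gives the upper $\ell_p$ estimate.

$(ii)$ Suppose that $Y$ has a nontrivial upper estimate, and let $(v_n)$ and $C$ be as in Theorem \ref{freeman}. There are $a_1,\ldots,a_r$ with $\sum|a_i|=1$ and $\|\sum a_iv_i\|\leqslant1/(4C)$. Let $(y_n)\subset B_Y$ be weakly null. Applying Theorem \ref{freeman} to the tails of a subsequence given by Proposition \ref{lim}$(i)$, we get $\Lim\|\sum a_iy_{n_i}\|\leqslant1/4$. Proposition \ref{lim}$(ii)$, applied to the positive and to the negative coefficients, gives $\Lim\|\sum|a_i|y_{n_i}\|\leqslant1/2$. Hence
$$b_r(Y)\leqslant\frac12+\sum_{i=1}^r(1-|a_i|)=r-\frac12.$$

Next, $b_{rs}(Y)\leqslant b_r(Y)b_s(Y)$. Indeed, if $b>b_r(Y)$ and $(y_n)\subset B_Y$ is weakly null, there are $F_1<F_2<\ldots$ in $[\nn]^r$ for which the sums $\sum_{n\in F_j}y_n$ form a weakly null sequence in $bB_Y$. Thus $b_N(Y)<N$ implies the hypothesis of $(i)$ for some $\alpha$, after replacing $N$ by $2$ if $N=1$. It follows that $Y$ has $(S_p)$ for some $p>1$ and that $b_r(Y)/r\to0$. The remaining implications are immediate.
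\end{proof}

\section{Combinatorics}

In this section we prove the following quantitative form of the concentration inequality.

\begin{theorem}\label{conc}
Let $0<\ee<1$, suppose that $b_r(Y)<\ee r$, and let $k\geqslant\lceil1/\ee\rceil^{r+1}$. If $f:J_k\to Y$ is $1$-Lipschitz and has relatively weakly compact range, then there is $N\in[\nn]$ such that $\diam f([N]^k)\leqslant8\ee k$.
\end{theorem}

Fix $\ee,r,k$, and $f$ as in the statement, and let $K$ be the weak closure of the range of $f$. The sets $K$ and $K-K$ are weakly compact and lie in a separable subspace, so they are weakly metrizable.

\begin{lemma}\label{extend}
There are $M\in[\nn]$ and a $K$-valued map $g$, defined on the subsets of $M$ with at most $k$ elements, such that
\begin{enumerate}[(i)]
\item $g=f$ on $[M]^k$,
\item if $|A|<k$, then $g(A\cup\{n\})\to g(A)$ weakly as $n\to\infty$ in $M$,
\item $\|g(A)-g(B)\|\leqslant|A\triangle B|$ for all $A,B$.
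\end{enumerate}
\end{lemma}

\begin{proof}
Define $g$ on sets of size $k-1,k-2,\ldots,0$ in turn. At each stage a diagonal argument gives an infinite subset along which the countably many limits in $(ii)$ exist.

For $(iii)$, we may pass from $A$ to $B$ through $A\cap B$. So it suffices to prove $\|g(A\cup\{a\})-g(A)\|\leqslant1$ when $|A|<k$ and $a\notin A$. If $|A|=k-1$, this difference is the weak limit of the vectors $f(A\cup\{a\})-f(A\cup\{n\})\in B_Y$. If $|A|<k-1$, it is the weak limit of $g(A\cup\{a,n\})-g(A\cup\{n\})$, and we use downward induction on $|A|$.
\end{proof}

For subsets $H<D$ of $M$ with $|H|+|D|\leqslant k$, put $z_H(\varnothing)=0$ and, if $D\neq\varnothing$,
$$z_H(D)=g(H\cup D)-g\bigl(H\cup(D\setminus\{\min D\})\bigr)\in B_Y\cap(K-K).$$
Deleting the elements of a set $B$ from left to right gives
\begin{equation}\label{tele}
g(H\cup B)-g(H)=\sum_{b\in B}z_H\bigl(B\cap[b,\infty)\bigr).
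\end{equation}

\begin{lemma}\label{pad}
Let $H,D$ be as above and let $M'\in[M]$. There are sets $E_1<E_2<\ldots$ in $M'$, each of size $k-|H|-|D|$ and lying after $H\cup D$, such that $z_H(D\cup E_i)\to z_H(D)$ weakly.
\end{lemma}

\begin{proof}
If $|H|+|D|=k$, take $E_i=\varnothing$. Otherwise Lemma \ref{extend}$(ii)$ shows that $z_H(D\cup\{n\})\to z_H(D)$ weakly. This includes the case $D=\varnothing$, since $z_H(\{n\})=g(H\cup\{n\})-g(H)$. Fix a metric for the weak topology of $K-K$. Choose the elements of $E_i$ one at a time, so that each moves the value of $z_H$ by less than $1/(ik)$ in this metric.
\end{proof}

\begin{lemma}\label{ramsey}
After replacing $M$ by an infinite subset, we have
$$\Bigl\|\sum_{j=1}^rz_H(D_j)\Bigr\|<\ee r$$
whenever $H<D_1<\ldots<D_r$ are subsets of $M$ with $|H|<k$ and $|D_j|=k-|H|$ for all $j$.
\end{lemma}

\begin{proof}
Fix $0\leqslant h<k$. A set of size $h+r(k-h)$ splits uniquely as $H<D_1<\ldots<D_r$ with $|H|=h$ and $|D_j|=k-h$. Color it according to whether the inequality holds, and let $M'$ be an infinite homogeneous set. Take $H\in[M']^h$. Lemma \ref{pad}, with $D=\varnothing$, gives $E_1<E_2<\ldots$ in $M'$ such that $(z_H(E_i))_i$ is a weakly null sequence in $B_Y$. Since $b_r(Y)<\ee r$, some $r$ of its terms have a sum of norm less than $\ee r$. By homogeneity, the inequality holds throughout $M'$. Repeat this for each $h$.
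\end{proof}

\begin{proof}[Proof of Theorem \ref{conc}]
Let $M$ be as in Lemma \ref{ramsey}. For $n\in M$, there are finitely many pairs $H<D$ of subsets of $M\cap[1,n]$ with $|H|+|D|\leqslant k$. By Lemma \ref{pad} and Mazur's theorem, there is $n^+\in M$ with $n^+>n$ such that for each of these pairs,
\begin{equation}\label{mazur}
\operatorname{dist}\Bigl(z_H(D),\ \operatorname{conv}\bigl\{z_H(D\cup E):E\subset M\cap(n,n^+),\ |H|+|D|+|E|=k\bigr\}\Bigr)\leqslant\ee.
\end{equation}
Let $N=\{n_1,n_2,\ldots\}$, where $n_1=\min M$ and $n_{i+1}=n_i^+$. It suffices to show that $\|g(A)-g(\varnothing)\|\leqslant4\ee k$ for each $A\in[N]^k$.

Suppose instead that $y^*(g(A)-g(\varnothing))>4\ee k$ for some $A\in[N]^k$ and $y^*\in B_{Y^*}$. Let $A_i$ consist of the first $i$ elements of $A$. As in the rising sun lemma, choose $h\in\{0,\ldots,k\}$ minimizing
$$s(i)=y^*(g(A_i))-3\ee i,$$
and put $H=A_h$. We have $s(k)-s(h)\geqslant s(k)-s(0)>\ee k$, while $s$ increases by at most $1$ in each step. Hence $k-h>\ee k$. By minimality,
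\begin{equation}\label{sun}
y^*\bigl(g(A_{h+l})-g(H)\bigr)\geqslant3\ee l\qquad(0\leqslant l\leqslant k-h).
\end{equation}

Put $l_0=0$ and $l_j=\lceil1/\ee\rceil^j$ for $1\leqslant j\leqslant r$. Then $l_{j-1}\leqslant\ee l_j$ and $l_r\leqslant\ee k<k-h$. Let $B_j=A_{h+l_j}\setminus A_{h+l_{j-1}}$. The set $H\cup B_j$ is obtained from $A_{h+l_j}$ by deleting $l_{j-1}$ elements. By \eqref{sun} and Lemma \ref{extend}$(iii)$,
$$y^*\bigl(g(H\cup B_j)-g(H)\bigr)\geqslant3\ee l_j-l_{j-1}\geqslant2\ee|B_j|.$$
By \eqref{tele}, some nonempty final segment $C_j$ of $B_j$ satisfies $y^*(z_H(C_j))\geqslant2\ee$.

Apply \eqref{mazur} to the pair $H<C_j$ with $n=\max B_j$. We obtain $E_j\subset M\cap(n,n^+)$ such that $D_j=C_j\cup E_j$ has $k-h$ elements and $y^*(z_H(D_j))\geqslant\ee$. Since $A\subset N$, we have $(\max B_j)^+\leqslant\min B_{j+1}$ for $j<r$, so $H<D_1<\ldots<D_r$. But then
$$\Bigl\|\sum_{j=1}^rz_H(D_j)\Bigr\|\geqslant\sum_{j=1}^ry^*(z_H(D_j))\geqslant\ee r,$$
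contrary to Lemma \ref{ramsey}.
\end{proof}

\section{Theorems \ref{main1} and \ref{main2}}

For the converse implications we construct an embedding of $\Delta_\infty$. We use the barycentric gluing method of Ribe \cite{Ri} and Baudier \cite{Bau}.

\begin{proposition}\label{embed}
If $Y$ has no nontrivial upper estimate, then there is a bi-Lipschitz embedding of $\Delta_\infty$ into $Y$ under which each $[\nn]^k$ has relatively weakly compact image.
\end{proposition}

\begin{proof}
Let $Y_0$ be a closed hyperplane of $Y$. The distance from the terms of a weakly null sequence to $Y_0$ tends to zero, so $b_r(Y_0)=b_r(Y)=r$ for all $r$, by Lemma \ref{linear}. For each integer $s\geqslant0$, choose a weakly null $(y^s_m)_m\subset B_{Y_0}$ such that every sum of $2^{s+1}$ distinct terms has norm at least $2^{s+1}-1/2$. By the triangle inequality, every sum of $j\leqslant2^{s+1}$ distinct terms has norm at least $j/2$.

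For fixed $s$, there are finitely many functions of $m_1<\ldots<m_k$ of the form
$$\Bigl\|\sum_{i=1}^ka_iy^{s_i}_{m_i}\Bigr\|,\qquad k\leqslant2^{s+3},\quad s_i\in\{s,s+1\},\quad a_i\in2^{-s}\mathbb Z\cap[-1,1].$$
By Proposition \ref{lim}$(i)$, there are $M\in[\nn]$ and $t_0<t_1<\ldots$ such that each of these functions is within $1/16$ of its iterated limit on subsets of $M\cap[t_s,\infty)$. Choose an injection $(s,n)\mapsto m(s,n)\in M$ with $m(s,n)\geqslant t_s$.

Let $u_n:[1,\infty)\to B_{Y_0}$ be affine on each interval $[2^s,2^{s+1}]$, with $u_n(2^s)=y^s_{m(s,n)}$. Its speed at $\tau$ is at most $4/\tau$, so
\begin{equation}\label{speed}
\|u_n(\tau)-u_n(\sigma)\|\leqslant4(\tau-\sigma)/\sigma\qquad(1\leqslant\sigma\leqslant\tau).
\end{equation}
Put $F(A)=\sum_{n\in A}u_n(|A|)$. Let $A\neq B$ with $|A|\leqslant|B|=\tau\in[2^s,2^{s+1}]$, and set
$$u=\sum_{n\in B\setminus A}u_n(\tau)-\sum_{n\in A\setminus B}u_n(\tau).$$
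By \eqref{speed}, $\|F(B)-F(A)-u\|\leqslant4(|B|-|A|)$. Clearly $\|u\|\leqslant|A\triangle B|$.

The number $\|u\|$ is a value of one of the functions above. One of the two rows $s,s+1$ has weight at least $1/2$ in the vectors $u_n(\tau)$. By Proposition \ref{lim}$(ii)$, we can bound the iterated limit from below by keeping only the terms from this row with $n\in B\setminus A$. Since $|B\setminus A|\geqslant|A\triangle B|/2$,
$$\|u\|\geqslant\frac{|B\setminus A|}{4}-\frac1{16}\geqslant\frac{|A\triangle B|}{16}.$$
Therefore
$$\frac{|A\triangle B|}{16}\leqslant\|F(B)-F(A)\|+4(|B|-|A|)\leqslant9|A\triangle B|.$$
So $A\mapsto(F(A),4|A|)$ is a bi-Lipschitz embedding into $Y_0\oplus_1\rr$, which is isomorphic to $Y$. Finally, $F([\nn]^k)$ consists of sums of $k$ terms of the weakly null sequence $(u_n(k))_n$, and so it is relatively weakly compact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
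By Lemma \ref{linear}, conditions $(1)$ and $(2)$ are equivalent and imply $b_r(Y)/r\to0$. Theorem \ref{conc} then gives $(3)$. If $(1)$ fails, restrict the embedding of Proposition \ref{embed} to $[\nn]^k$, where $|A\triangle B|=2d(A,B)$. Every $[M]^k$ has diameter $k$ in $J_k$, so $(3)$ fails.
\end{proof}

We will use James's theorem \cite{J} that if $Y$ is not reflexive, there are $(y_n)\subset B_Y$ and $(y_m^*)\subset B_{Y^*}$ such that
\begin{equation}\label{james}
y_m^*(y_n)=1/2\ \text{ for }m\leqslant n,\qquad y_m^*(y_n)=0\ \text{ for }m>n.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main2}]
$(1)\Rightarrow(2)$. A Lipschitz map on $J_k$ has bounded range, so Theorem \ref{main1} applies.

$(2)\Rightarrow(3)$. Since $\diam[M]^k=k$, condition $(2)$ rules out embeddings with uniformly bounded distortion. If $Y$ is not reflexive, take $(y_n)$ as in \eqref{james}. The map $f(A)=\sum_{n\in A}y_n$ is $2$-Lipschitz on $J_k$, and $y^*_{\min B}(f(B)-f(A))=k/2$ whenever $A<B$. This contradicts $(2)$.

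$(3)\Rightarrow(4)$. The space $\Delta_\infty$ contains each $J_k$ with all distances doubled.

$(4)\Rightarrow(1)$. This follows from Proposition \ref{embed}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stable}]
Let $F:X\to Y$ be a coarse Lipschitz embedding with constant $C$, where $Y$ has the uniform Banach--Saks property. If $f:J_k\to X$ is $1$-Lipschitz, then $F\circ f$ is $2C$-Lipschitz, because nonzero distances in $J_k$ are at least $1$. Given $\ee>0$ and $k\geqslant k_0(\ee)$, there is $M$ such that $\diam F(f([M]^k))\leqslant2C\ee k$. Then $\diam f([M]^k)\leqslant2C^2\ee k+C^2$. So $X$ satisfies condition $(2)$ of Theorem \ref{main2}.
\end{proof}

\section{Fixed points}

Let $T$ be a nonexpansive self-map of a nonempty, weakly compact, convex set. By Zorn's lemma there is a minimal nonempty, closed, convex, $T$-invariant subset $K$. The lemma of Goebel \cite{G} and Karlovitz \cite{Kar} states that
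\begin{equation}\label{gk}
x_j\in K,\quad\|Tx_j-x_j\|\to0\quad\Longrightarrow\quad\|x_j-y\|\to\diam K\ \text{ for all }y\in K.
\end{equation}
We will use the resolvents of $T$ to build Lipschitz maps on the Johnson graphs which cannot concentrate. Composing resolvents of increasing accuracy, and taking weak limits of the outputs along an approximate fixed point sequence, are devices found in \cite{OAI}. Such compositions are also used in \cite{Ba}.

\begin{proof}[Proof of Theorem \ref{fpp}]
Suppose that $Y$ has a nontrivial upper estimate and that $T$, as above, has no fixed point. Then $\diam K>0$, and after rescaling, $\diam K=1$. For $m\in\nn$ and $x\in K$, the contraction principle gives a unique $R_mx\in K$ with
$$R_mx=\frac1mx+\Bigl(1-\frac1m\Bigr)TR_mx.$$
Subtracting two such equations shows that $R_m$ is nonexpansive. We also have $R_mx-TR_mx=(x-TR_mx)/m$ and $\|R_mx-x\|\leqslant(1-1/m)(\|R_mx-x\|+\|Tx-x\|)$. Hence
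\begin{equation}\label{res}
\|TR_mx-R_mx\|\leqslant1/m,\qquad\|R_mx-x\|\leqslant m\|Tx-x\|.
\end{equation}

Fix $o\in K$, and fix $k\geqslant2$ for which Theorem \ref{main1}$(3)$ applies with $\ee=1/8$. For $a\in\nn$, define $V_a:K\to K$ by
$$V_ax=R_{k^a}\Bigl(\Bigl(1-\frac1k\Bigr)x+\frac1ko\Bigr).$$
Each $V_a$ is $(1-1/k)$-Lipschitz. If $w\in V_b(K)$ and $b>a$, then $\|Tw-w\|\leqslant k^{-b}$ by \eqref{res}, and so
\begin{equation}\label{step}
\|V_aw-w\|\leqslant\frac1k+\|R_{k^a}w-w\|\leqslant\frac2k.
\end{equation}
For $A=\{a_1<\ldots<a_l\}$, let $V_A=V_{a_1}\circ\cdots\circ V_{a_l}$, where $V_\varnothing$ is the identity. Define $f:J_k\to K$ by
$$f(A)=\operatorname*{weak-lim}_{n,\uu}V_AV_no.$$

Let $A$ be a finite set, $a\notin A$, and $n>\max(A\cup\{a\})$. Apply \eqref{step} to $w=V_{A\cap(a,\infty)}V_no$, and then apply the nonexpansive map $V_{A\cap[1,a)}$. This gives $\|V_{A\cup\{a\}}V_no-V_AV_no\|\leqslant2/k$. By weak lower semicontinuity of the norm, $\|f(A)-f(B)\|\leqslant2|A\triangle B|/k$, that is, $\Lip(f)\leqslant4/k$. Theorem \ref{main1} gives $M\in[\nn]$ with $\diam f([M]^k)\leqslant1/2$.

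On the other hand, for $A\in[\nn]^k$,
$$\|V_Ao-f(A)\|\leqslant\diam V_A(K)\leqslant(1-1/k)^k<1/e.$$
Choose $A_0<A_1<\ldots$ in $[M]^k$ and put $x_j=V_{A_j}o$. Then $\|Tx_j-x_j\|\leqslant k^{-\min A_j}\to0$, while
$$\|x_j-f(A_0)\|\leqslant\frac1e+\frac12<1$$
for all $j$. Since $f(A_0)\in K$, this contradicts \eqref{gk}.
\end{proof}

\section{Examples}

We now prove Theorem \ref{example}. Fix $1<q<p<\infty$, and let $1/q+1/q'=1$. We first construct a family of Lipschitz functions on $\ell_q$ which determines distances up to a constant. These functions are designed so that erasing a block of coordinates also cancels the contribution of the next block, unless the next block carries more weight. This yields an upper $c_0$ estimate for sequences of measures. We then obtain a reflexive space by interpolation, as in \cite{DFJP}, and sum a sequence of renormings, as in the examples of Kalton \cite{Ka}.

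For a seminorm $\|\cdot\|$ and a bounded sequence $y=(y_n)$, put
$$D_r(y,\|\cdot\|)=\Lim\Bigl\|\sum_{i=1}^ry_{n_i}-\sum_{i=r+1}^{2r}y_{n_i}\Bigr\|.$$
This is subadditive in $y$ and at most $2r\lim_\uu\|y_n\|$.

\begin{lemma}\label{sum}
If $\|\cdot\|^p=\sum_{i\in I}\|\cdot\|_i^p$ for a countable family of seminorms, then
$$D_r(y,\|\cdot\|)\leqslant\Bigl(\sum_{i\in I}D_r(y,\|\cdot\|_i)^p\Bigr)^{1/p}+(2r)^{1/p}\sup_n\|y_n\|.$$
\end{lemma}

\begin{proof}
Let $a_n=(\|y_n\|_i)_{i\in I}\in\ell_p(I)$, and let $a\in\ell_p(I)$ be the coordinatewise $\uu$-limit. Given $\eta>0$, choose a finite $I_0\subset I$ with $\|Qa\|_p<\eta$, where $Q$ is restriction to $I\setminus I_0$. The seminorms indexed by $I_0$ contribute at most the first term. The others contribute at most
$$\Lim\Bigl\|\sum_{j=1}^{2r}Qa_{n_j}\Bigr\|_p\leqslant2r\eta+(2r)^{1/p}\lim_\uu\|Q(a_n-a)\|_p\leqslant2r\eta+(2r)^{1/p}\bigl(\sup_n\|y_n\|+\eta\bigr),$$
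because $Q(a_n-a)$ tends to zero coordinatewise along $\uu$.
\end{proof}

\begin{rem}\label{hamming}
In $\ell_2$ we have $D_r(y,\|\cdot\|)\leqslant\sqrt{2r}\lim_\uu\|y_n\|$. By the triangle inequality, the same holds in $\ell_1^k(\ell_2)$. Lemma \ref{sum} with $p=2$ and Proposition \ref{lim}$(ii)$ give $b_r(Y)\leqslant2\sqrt{2r}$ for the space $Y$ of Section \ref{idea}.
\end{rem}

Consider the following data:
\begin{enumerate}[(a)]
\item a finite set $S\subset\nn$, and a nonempty set $I$ which is the intersection of $S$ with an interval,
\item numbers $w_i>0$ for $i\in S$,
\item functions $\psi_i:\rr\to[0,1]$ for $i\in S$, with $\psi_i(0)=1$ and $\Lip(\psi_i)\leqslant1/w_i$.
\end{enumerate}
Let $m$ be the measure $m(E)=\sum_{i\in E\cap S}w_i^q$. For $h:S\to\rr$ and $i\in S$, define the one-sided maximal function
$$\mathcal Mh(i)=\max_{l\in S,\ l\leqslant i}\frac1{m([l,i])}\int_{[l,i]}|h|\,dm.$$
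Then
\begin{equation}\label{hl}
\|\mathcal Mh\|_{L_q(m)}\leqslant q'\|h\|_{L_q(m)}.
\end{equation}
To see this, replace the points $i\in S$ by adjacent intervals of lengths $w_i^q$. In the interior of the $i$th interval, the left-sided maximal function of the resulting step function is at least $\mathcal Mh(i)$. The one-sided maximal operator on $L_q(\rr)$ has norm at most $q'$ by the theorem of Hardy and Littlewood \cite{HL}.

For $x\in\ell_q$, let $\psi^x(i)=\psi_i(x_i)$, and define
$$\gamma_i(x)=\max\{0,\,1-2\mathcal M\psi^x(i)\},\qquad\varphi(x)=m(I)^{-1/q'}\sum_{i\in I}w_i^q\gamma_i(x).$$
Let $\Phi$ be the set of all functions $\varphi$ obtained in this way. Note that $\gamma_i(x)$ depends only on $x_1,\ldots,x_i$, and that it vanishes when $\psi_i(x_i)=1$, in particular when $x_i=0$. For $G\subset\nn$, write $Gx=1_Gx$, and put $C_q=(1-2^{-1/q'})^{-1}$.

\begin{lemma}\label{gates}
\begin{enumerate}[(i)]
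\item For $u,v\in\ell_q$,
$$\frac14\|u-v\|\leqslant\sup_{\varphi\in\Phi}|\varphi(u)-\varphi(v)|\leqslant2q'\|u-v\|.$$
\item Let $h_0<h_1<\ldots<h_t$, $H=[1,h_0]$, and $W_j=(h_{j-1},h_j]$. For each $\varphi\in\Phi$, there are $\varphi_j\in\Phi$ and $c_j\geqslant0$ such that $\sum_{j=1}^tc_j\leqslant C_q$ and
$$\varphi((H\cup W_j)x)-\varphi(Hx)=c_j\varphi_j(x)\qquad(x\in\ell_q,\ 1\leqslant j\leqslant t).$$
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ By sublinearity of $\mathcal M$, H\"older's inequality, and \eqref{hl},
$$|\varphi(u)-\varphi(v)|\leqslant2\|\mathcal M(\psi^u-\psi^v)\|_{L_q(m)}\leqslant2q'\|\psi^u-\psi^v\|_{L_q(m)}\leqslant2q'\|u-v\|.$$
For the lower bound, let $u\neq v$. After interchanging $u$ and $v$ if necessary, there is a finite set $S$ on which $u_i\neq v_i$ and $|u_i|\geqslant|v_i|$, such that $\|S(u-v)\|\geqslant\|u-v\|/2$. Take $I=S$, $w_i=|u_i-v_i|/2$, and $\psi_i(s)=\min\{1,|s-u_i|/w_i\}$. Since $w_i\leqslant|u_i|$, we have $\psi_i(0)=1$. Also $\psi_i(u_i)=0$ and $\psi_i(v_i)=1$. So $\varphi(v)=0$ and $\varphi(u)=m(S)^{1/q}\geqslant\|u-v\|/4$.

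$(ii)$ By the properties of $\gamma_i$ noted above,
\begin{equation}\label{piece}
\varphi((H\cup W_j)x)-\varphi(Hx)=m(I)^{-1/q'}\sum_{i\in I\cap W_j}w_i^q\gamma_i((H\cup W_j)x).
\end{equation}
Call $j$ \emph{active} if this function is not identically zero, and take $c_j=0$ for the other $j$. Put $a_j=m(I\cap W_j)$. For active $j$, the function \eqref{piece} is $c_j\varphi_j$, where $c_j=(a_j/m(I))^{1/q'}$. Here $\varphi_j\in\Phi$ is obtained by replacing $I$ with $I\cap W_j$, and replacing $\psi_i$ with the constant $1$ for $i\notin H\cup W_j$.

If $j$ is active, there are $x$ and $i\in I\cap W_j$ such that $\gamma_i(x')>0$, where $x'=(H\cup W_j)x$. Let $l$ be the least element of $I$ greater than $h_0$. Then $S\cap[l,i]\subset I$, and the $m$-average of $\psi^{x'}$ over $[l,i]$ is less than $1/2$. But $\psi^{x'}=1$ on $I\cap(W_1\cup\ldots\cup W_{j-1})\subset[l,i]$. Hence
$$a_1+\ldots+a_{j-1}<\frac12m([l,i])\leqslant\frac12(a_1+\ldots+a_j).$$
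Thus the partial sums at least double at each active index. If $j$ is followed by exactly $d$ active indices, then $a_j\leqslant2^{-d}m(I)$. It follows that $\sum_jc_j\leqslant\sum_{d\geqslant0}2^{-d/q'}=C_q$.
\end{proof}

Let $B$ be the unit ball of $\ell_q$ with the weak topology. Let $V=C(B)^*$ be the space of signed Borel measures on $B$, with the total variation norm $\|\cdot\|_\tv$. Each $\varphi\in\Phi$ is continuous on $B$, since it is Lipschitz and depends on finitely many coordinates. Also $\varphi(0)=0$. Define the seminorm
$$\|\mu\|_\Phi=\sup_{\varphi\in\Phi}\Bigl|\int\varphi\,d\mu\Bigr|\leqslant2q'\|\mu\|_\tv.$$
Call a sequence $(\mu_n)\subset V$ \emph{almost bounded} if for each $\eta>0$ there is a $\|\cdot\|_\tv$-bounded sequence $(\nu_n)$ with $\sup_n\|\mu_n-\nu_n\|_\Phi<\eta$.

\begin{lemma}\label{c0}
If $\mu=(\mu_n)$ is almost bounded, then $D_r(\mu,\|\cdot\|_\Phi)\leqslant2C_q\lim_\uu\|\mu_n\|_\Phi$ for every $r$.
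\end{lemma}

\begin{proof}
By approximation, we may assume that $(\mu_n)$ is bounded in total variation. Subtracting its weak$^*$ limit along $\uu$ does not change $D_r$, and at most doubles $\lim_\uu\|\mu_n\|_\Phi$. So we assume that the weak$^*$ limit is zero, fix $\theta>\lim_\uu\|\mu_n\|_\Phi$, and show that $D_r(\mu,\|\cdot\|_\Phi)\leqslant C_q\theta$.

Let $\pi$ be the weak$^*$ limit of $(|\mu_n|)$ along $\uu$, and let $\eta>0$. By dominated convergence, there is $h_0$ with $\int\|(h_0,\infty)x\|\,d\pi(x)<\eta$. Put $H=[1,h_0]$. For each $h\geqslant h_0$, the function $x\mapsto\|(h_0,h]x\|$ is continuous on $B$. The functions $x\mapsto\varphi(Hx)$, $\varphi\in\Phi$, form a relatively compact subset of $C(B)$ by the Arzel\`a--Ascoli theorem. Hence, once $h_{j-1}$ is given, the set of $n_j$ satisfying
$$\|\mu_{n_j}\|_\Phi<\theta,\qquad\sup_{\varphi\in\Phi}\Bigl|\int\varphi(Hx)\,d\mu_{n_j}\Bigr|<\eta,\qquad\int\|(h_0,h_{j-1}]x\|\,d|\mu_{n_j}|<\eta$$
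belongs to $\uu$. For any such $n_j$, choose $h_j>h_{j-1}$ with $\int\|(h_j,\infty)x\|\,d|\mu_{n_j}|<\eta$.

Suppose that $n_1,\ldots,n_{2r}$ are chosen in this way, and let $W_j=(h_{j-1},h_j]$. Then $\int\|x-(H\cup W_j)x\|\,d|\mu_{n_j}|<2\eta$. For $\varphi\in\Phi$, Lemma \ref{gates} gives
$$\Bigl|\int\varphi\,d\mu_{n_j}\Bigr|\leqslant\Bigl|\int\bigl(\varphi((H\cup W_j)x)-\varphi(Hx)\bigr)d\mu_{n_j}\Bigr|+(4q'+1)\eta\leqslant c_j\theta+(4q'+1)\eta.$$
Summing over $j$, we get $D_r(\mu,\|\cdot\|_\Phi)\leqslant C_q\theta+2r(4q'+1)\eta$. Let $\eta\to0$.
\end{proof}

For integers $j\geqslant0$, define seminorms on $V$ by
$$\|\mu\|_{(j)}=\inf_{\nu\in V}\bigl(2^j\|\mu-\nu\|_\Phi+2^{-(p-1)j}\|\nu\|_\tv\bigr)\leqslant\min\bigl\{2^j\|\mu\|_\Phi,\ 2^{-(p-1)j}\|\mu\|_\tv\bigr\}.$$
On the space of finitely nonzero sequences $y=(y(s))_{s\geqslant0}$ in $V$, put
\begin{equation}\label{norm}
\|y\|^p=\sum_{s\geqslant0}\Bigl(\|y(s)\|_\Phi^p+\sum_{j\geqslant0}2^{-sp}\|y(s)\|_{(j)}^p\Bigr).
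\end{equation}
Let $Y_{p,q}$ be the completion of the quotient by the vectors of seminorm zero.

\begin{lemma}\label{refl}
The space $Y_{p,q}$ is reflexive and has $(S_{p_0})$ for every $1<p_0<p$.
\end{lemma}

\begin{proof}
Fix $r$, and choose the integer $l\geqslant0$ with $2^{l-1}<r^{1/p}\leqslant2^l$. Suppose that $\mu=(\mu_n)\subset V$ satisfies $\sup_{n,j}\|\mu_n\|_{(j)}<\infty$. Then $\mu$ is almost bounded, so Lemma \ref{c0} gives
\begin{equation}\label{low}
D_r(\mu,\|\cdot\|_{(j)})\leqslant2C_q2^j\lim_\uu\|\mu_n\|_\Phi.
\end{equation}
For fixed $j$, choose $\nu_n$ attaining the infimum defining $\|\mu_n\|_{(j)}$ to within $1/n$. Then $(\nu_n)$ is bounded in total variation, and $(\mu_n-\nu_n)$ is almost bounded. Using Lemma \ref{c0} and $r2^{-(p-1)l}\leqslant2^l$, we get
\begin{equation}\label{high}
\begin{aligned}
D_r(\mu,\|\cdot\|_{(j+l)})&\leqslant2^{j+l}\,2C_q\lim_\uu\|\mu_n-\nu_n\|_\Phi+2^{-(p-1)(j+l)}\,2r\lim_\uu\|\nu_n\|_\tv\\
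&\leqslant2C_q2^l\lim_\uu\|\mu_n\|_{(j)}.
\end{aligned}
\end{equation}

Now let $y=(y_n)$ consist of finitely nonzero sequences with $\|y_n\|\leqslant1$. For each $s$, the preceding estimates apply to $(y_n(s))_n$. Use Lemma \ref{c0} for the seminorm $\|\cdot\|_\Phi$, use \eqref{low} for $\|\cdot\|_{(j)}$ with $j<l$, and use \eqref{high} for the remaining seminorms. Since $1+\sum_{j<l}2^{jp}\leqslant2^{lp}$, the sum of the $p$th powers of $D_r$ over all the seminorms in \eqref{norm} is at most
$$(2C_q2^l)^p\sum_{s\geqslant0}\Bigl(\lim_\uu\|y_n(s)\|_\Phi^p+\sum_{j\geqslant0}2^{-sp}\lim_\uu\|y_n(s)\|_{(j)}^p\Bigr)\leqslant(2C_q2^l)^p.$$
By Lemma \ref{sum},
$$D_r(y,\|\cdot\|)\leqslant(4C_q+2)r^{1/p}.$$
By density, this holds for every sequence in the unit ball of $Y_{p,q}$. A sequence satisfying \eqref{james} has $D_r\geqslant r/2$ for all $r$, so $Y_{p,q}$ is reflexive. Proposition \ref{lim}$(ii)$ gives $b_r(Y_{p,q})\leqslant(4C_q+2)r^{1/p}$, and Lemma \ref{linear}$(i)$ finishes the proof.
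\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
Since $p$ may be taken arbitrarily large in Lemma \ref{refl}, it suffices to embed $\ell_q$ into $Y_{p,q}$. For $\|x\|\leqslant2^s$, let $F_s(x)=2^s\delta_{2^{-s}x}\in V$. Then $\|F_s(0)\|_\Phi=0$, and Lemma \ref{gates}$(i)$ gives
\begin{equation}\label{bilip}
\frac14\|x-x'\|\leqslant\|F_s(x)-F_s(x')\|_\Phi\leqslant2q'\|x-x'\|.
\end{equation}
Let $\kappa=1/(16q')$. Choose a Lipschitz function $\chi:[0,\infty)\to[0,1]$ which equals $1$ on $[\kappa/4,1/2]$ and vanishes outside $[\kappa/8,1]$. Define $\Psi:\ell_q\to Y_{p,q}$ by
$$\Psi(x)(s)=\chi(2^{-s}\|x\|)F_s(x),$$
interpreted as zero when $\|x\|>2^s$.

The number of nonzero coordinates of $\Psi(x)$ is bounded independently of $x$. By \eqref{bilip} and the bound $\|F_s(x)\|_\Phi\leqslant2q'2^s$, each map $x\mapsto\Psi(x)(s)$ is $2q'(1+\Lip(\chi))$-Lipschitz for $\|\cdot\|_\Phi$. Since $\|\Psi(x)(s)\|_\tv\leqslant2^s$,
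$$\sum_{j\geqslant0}2^{-sp}\|\Psi(x)(s)\|_{(j)}^p\leqslant\sum_{j\geqslant0}2^{-p(p-1)j}<\infty.$$
Therefore $\|\Psi(x)-\Psi(x')\|\leqslant C\|x-x'\|+C$ for some $C$ depending only on $p$ and $q$.

For the lower estimate, suppose that $\|x-x'\|\geqslant1$ and $\|x\|\geqslant\|x'\|$. Then $\|x\|\geqslant1/2$, so there is $s\geqslant0$ with $1/4<2^{-s}\|x\|\leqslant1/2$. We estimate the $s$th coordinate in $\|\cdot\|_\Phi$. If $\|x'\|\geqslant\kappa\|x\|$, both cutoffs equal $1$, and \eqref{bilip} gives $\|\Psi(x)-\Psi(x')\|\geqslant\|x-x'\|/4$. Otherwise,
$$\|\Psi(x)-\Psi(x')\|\geqslant\|F_s(x)\|_\Phi-\|F_s(x')\|_\Phi\geqslant\Bigl(\frac14-2q'\kappa\Bigr)\|x\|=\frac{\|x\|}8\geqslant\frac{\|x-x'\|}{16}.$$
So $\Psi$ is a coarse Lipschitz embedding.
\end{proof}

\end{document}
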